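\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage[top=3.2cm,bottom=3.2cm,left=3cm,right=3cm]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Corollary}[Lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{Examples}[Lemma]{Examples}
\newtheorem{Remark}[Lemma]{Remark}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\one}{\mathbf{1}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}

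\begin{document}

\title{\textbf{The support of rough incompressible stochastic flows and of the scalars they transport}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the transport equation on the torus with a homogeneous incompressible Gaussian velocity that is white in time, excites all Fourier modes and has a merely continuous covariance. We determine the support of its Le Jan--Raimond flow for the uniform strong operator topology. Either the flow conserves energy and the Stroock--Varadhan description holds, or the support consists of all doubly stochastic evolution systems. The Kraichnan model with any exponent $\alpha\in(0,1)$ is of the second kind. A scalar in this model follows a continuous curve in $L^2$ with positive probability, to any accuracy, if and only if the curve starts at the initial datum and decreases in the convex order. The same holds for bounded solutions to the two-dimensional Euler equations with Kraichnan noise.
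\end{abstract}

\noindent{\bf Keywords:} support theorem, Kraichnan model, stochastic flow of kernels, anomalous dissipation, doubly stochastic operator, convex order.

\section{Support representations via majorization}

The support of a random evolution lists the deterministic scenarios that it can follow with positive probability, up to an arbitrarily small error. For diffusions with smooth coefficients, Stroock and Varadhan~\cite{SV} showed that these scenarios are the limits of solutions to the control system in which a smooth signal replaces the noise. Gy\"ongy~\cite{Gy} obtained this description for linear stochastic partial differential equations with regular coefficients. For stochastic flows of diffeomorphisms it is due to Kunita~\cite{Ku} and to Dereich and Dimitroff~\cite{DD}, and Gess et al.~\cite{GGvM} recently applied it to regular incompressible transport noise on the torus.

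The velocity in Kraichnan's model of turbulence~\cite{Kr} is only H\"older continuous in space. As predicted by Bernard et al.~\cite{BGK} and proven by Le Jan and Raimond~\cite{LJR}, particle trajectories then split. The flow consists of Markov kernels instead of maps, and a transported scalar loses energy, although its equation formally conserves it. The mean dissipation and the accompanying gain of regularity are analyzed by Rowan~\cite{Ro1,Ro2}, Galeati et al.~\cite{GGM} and Drivas et al.~\cite{DGP}, and for active scalars in~\cite{GLP,LT}. Crippa et al.~\cite{CLP} prove a large deviation principle as the noise vanishes. To our knowledge, the support at a fixed noise intensity has not been determined. Controlled flows conserve energy, so they cannot be expected to describe it. This article solves the support problem on the torus for every homogeneous incompressible noise that excites all modes.

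Let $d\geq2$ and $T>0$. We set $\T^d:=\R^d/\Z^d$ and $e_k(x):=e^{2\pi i k\cdot x}$. The space $H:=L^2(\T^d,\R)$ carries the norm $\|\cdot\|$ and the inner product $\la\cdot,\cdot\ra$, which are also used for vector-valued functions. The noise is specified by symmetric nonnegative definite $d\times d$ matrices $C_j=C_{-j}$, where $j\in\Z^d\setminus\{0\}$. It is defined on a filtered probability space $(\Omega,\F,(\F_t)_{t\geq0},P)$ that satisfies the usual conditions and carries independent $(\F_t)$-Brownian motions $W^1,W^2,\dots$ We also allow for a random drift $b$. The first two of the following conditions are in force throughout. In the third, $\Pi_j$ is the orthogonal projection onto $j^\perp$.

\begin{enumerate}[label=(C.\arabic*),ref=C.\arabic*,leftmargin=3em]
\item\label{C1} The kernel of $C_j$ is $\R j$ for each $j$, and $\sum_j\tr C_j<\infty$.
\item\label{C2} The process $b$ is progressively measurable and takes values in a bounded set of divergence-free, mean-zero fields in $H^1(\T^d,\R^d)$.
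\item\label{C3} There is $\alpha\in(0,1)$ such that $C_j=c_j|j|^{-d-2\alpha}\Pi_j$, where the numbers $c_j>0$ have a positive limit as $|j|\to\infty$.
\end{enumerate}

Thus, \eqref{C3} is the Kraichnan model. For each pair $\{j,-j\}$ we choose an orthonormal basis of $j^\perp$ consisting of eigenvectors $v$ of $C_j$, with eigenvalues $\lambda_v$. Let $(\sigma_n)$ enumerate all the fields $\sqrt{2\lambda_v}\,v\cos(2\pi j\cdot x)$ and $\sqrt{2\lambda_v}\,v\sin(2\pi j\cdot x)$. They form an orthogonal basis of the divergence-free, mean-zero fields in $L^2$ and satisfy
\[
\sum_n\sigma_n(x)\otimes\sigma_n(y)=C(x-y):=\sum_jC_je_j(x-y),\qquad\sum_n\|\sigma_n\|_\infty^2<\infty,\qquad\sigma_n\cdot\nabla\sigma_n=0.
\]
With $L_n:=\sigma_n\cdot\nabla$ we consider the stochastic transport equation
\begin{equation}\label{STE}
d\theta_t+b_t\cdot\nabla\theta_t\,dt+\sum_nL_n\theta_t\circ dW^n_t=0.
\end{equation}
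A \emph{solution} on $[s,T]$ is an adapted weakly continuous $H$-valued process $\theta$ such that $\|\theta_t\|$ is bounded by a constant and, for each $\varphi\in C^\infty(\T^d)$,
\begin{equation}\label{weak}
d\la\theta_t,\varphi\ra=\Big\la\theta_t,b_t\cdot\nabla\varphi+\frac12\sum_nL_n^2\varphi\Big\ra dt+\sum_n\la\theta_t,L_n\varphi\ra\,dW^n_t.
\end{equation}
It is \emph{bounded} if $\|\theta_t\|_\infty$ is bounded by a constant. We call it \emph{admissible} if $b=0$, or if it is bounded and~\eqref{C3} holds. The drift may depend on the solution, so nonlinear equations are included.

For $f,g\in H$ the \emph{convex order} $g\preceq f$ means that $\int\beta(g)\,dx\leq\int\beta(f)\,dx$ for all convex Lipschitz functions $\beta:\R\to\R$. A bounded operator $R$ on $H$ is \emph{doubly stochastic} if it preserves positivity and $R1=R^*1=1$.

\begin{Lemma}\label{basic}
\begin{enumerate}[(i)]
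\item Every admissible solution satisfies $\theta_t\preceq\theta_s$ a.s.\ whenever $s\leq t$.
\item Let $b=0$. There are random doubly stochastic operators $S_{s,t}$, weakly continuous in $(s,t)$, such that $S_{s,\cdot}f$ is the unique solution with value $f\in H$ at time $s$. Moreover, $S_{s,t}=S_{r,t}S_{s,r}$ a.s.\ whenever $s\leq r\leq t$.
\item Either each $S_{s,t}$ is a.s.\ an isometry, or $E[S_{s,t}^*S_{s,t}]$ is compact for all $s<t$. Under~\eqref{C3} the second case occurs.
\end{enumerate}
\end{Lemma}

We call the noise \emph{conservative} in the first case of (iii) and \emph{dissipative} in the second. The family $S$ is the flow of Le Jan and Raimond~\cite{LJR}. Dissipation under Kraichnan noise on the torus is known from~\cite{Ro1,Ro2}, and a related alternative for the mean energy on $\R^d$ is \cite[Theorem 1.1]{DGP}. We include a proof of the lemma, since we need compactness for arbitrary covariances and monotonicity for random drifts.

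A family $U=(U_{s,t})_{0\leq s\leq t\leq T}$ of bounded operators is \emph{strongly continuous} if $(s,t)\mapsto U_{s,t}f$ is continuous for each $f\in H$. We topologize such families by the seminorms $\sup_{s\leq t}\|U_{s,t}f\|$. The \emph{support} $\supp(S)$ consists of the strongly continuous families $U$ for which
\begin{equation}\label{tube}
P\Big(\max_{i\leq p}\ \sup_{0\leq s\leq t\leq T}\|S_{s,t}f_i-U_{s,t}f_i\|<\eps\Big)>0
\end{equation}
for all $\eps>0$, $p\in\mathbb N$ and $f_1,\dots,f_p\in H$. Likewise, $\supp(\theta)$ is the set of all $\phi\in C([0,T],H)$ such that $P(\sup_t\|\theta_t-\phi_t\|<\eps)>0$ for each $\eps>0$. These events are measurable by weak continuity. Strong continuity of the sample paths, a question raised in~\cite{CLP}, is neither assumed nor proven here. Remark~\ref{disc} shows that for $b=0$ the supports would not grow if discontinuous elements were allowed.

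A \emph{doubly stochastic evolution system} is a strongly continuous family of doubly stochastic operators with $U_{s,s}=I$ and $U_{s,t}=U_{r,t}U_{s,r}$ for $s\leq r\leq t$. A \emph{control} is a smooth time-dependent field $u$ that is divergence-free and has mean zero at each time. Its \emph{controlled flow} $\Phi^u$ consists of the unitary solution operators $\Phi^u_{s,t}$ of $\partial_t\psi+u\cdot\nabla\psi=0$. We can now state the two main results.

\begin{Theorem}\label{flowthm}
If the noise is dissipative, then $\supp(S)$ is the set of all doubly stochastic evolution systems. If it is conservative, then $\supp(S)$ is the set of those doubly stochastic evolution systems that consist of isometries, and this set is the closure of the controlled flows.
\end{Theorem}

\begin{Theorem}\label{scalarthm}
Let $\theta$ be an admissible solution on $[0,T]$ with deterministic initial value $f$. If the noise is dissipative, then
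\[
\supp(\theta)=\{\phi\in C([0,T],H)\,|\,\phi_0=f\text{ and }\phi_t\preceq\phi_s\text{ for all }s\leq t\}.
\]
Further, for $0<t_1<\dots<t_n\leq T$ the law of $(\theta_{t_1},\dots,\theta_{t_n})$ on $H^n$ has the support $\{(g_1,\dots,g_n)\,|\,g_n\preceq\dots\preceq g_1\preceq f\}$. If the noise is conservative, both statements hold with the additional constraint that all $\phi_t$ and $g_i$ have norm $\|f\|$.
\end{Theorem}

In particular, the Stroock--Varadhan description of $\supp(S)$ is valid precisely when there is no anomalous dissipation.

\begin{Examples}
Let~\eqref{C3} hold. The intensity of the noise plays no role in what follows.

(i) The support of $S$ contains the heat semigroup with any positive diffusivity and the nonlocal semigroups $e^{-(t-s)(-\Delta)^\gamma}$ with $\gamma\in(0,1)$. None of these is a limit of controlled flows.

(ii) Let $f$ have mean zero and let $h:[0,T]\to[0,1]$ be continuous and nonincreasing with $h(0)=1$. Then $\phi_t:=h(t)f$ decreases in the convex order. So every continuous nonincreasing energy profile starting at $\|f\|^2$ is followed to any accuracy with positive probability. This includes the constant profile and profiles that vanish after an arbitrarily short time.

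(iii) Let $d=2$, let $f$ be bounded with mean zero and let $b=\nabla^\perp\Delta^{-1}\theta$. Then~\eqref{STE} is the stochastic Euler equation in vorticity form, and~\eqref{C2} holds automatically. Theorem~\ref{scalarthm} applies to every bounded martingale solution, whether or not it is unique. The support is the same as for the passive scalar.
\end{Examples}

The paper is organized along the proof. Section~\ref{S2} collects preliminaries and states Theorem~\ref{step}, an approximation result on a single time interval from which both support theorems follow. Section~\ref{S3} shows, by means of the mean energy spectrum, that dissipative noise removes fine oscillations. In Section~\ref{S4} we steer a solution along any controlled flow by a change of measure, and we construct controls that create the required oscillations. Section~\ref{S5} completes the proofs.

\section{Preparations and an approximation result on one interval}\label{S2}

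\subsection{Doubly stochastic operators and two elementary bounds}

A bounded operator $R$ is doubly stochastic if and only if $Rf\preceq f$ for all $f\in H$. One implication is Jensen's inequality, and the other follows by choosing $\beta(x)=\pm x$, $|x|$ and $|x-1|$. Such operators are given by Markov kernels and form a weakly closed set of contractions.

The relation $g\preceq f$ is closed in $H\times H$ and implies $\|g\|\leq\|f\|$ and $\|g\|_\infty\leq\|f\|_\infty$. For fixed $f$, the set of all $g\preceq f$ is convex and hence weakly closed. We will use the theorem of Ryff~\cite{Ry}:
\begin{equation}\label{Ryff}
\text{if $g\preceq f$, then $g=Rf$ for some doubly stochastic operator $R$.}
\end{equation}

Expanding the squares shows that $\|g'\|\leq\|g\|$ and $\|f'\|=\|f\|$ imply
\begin{equation}\label{ws}
\|g'-f'\|^2\leq\|g-f\|^2+2|\la g',f'\ra-\la g,f\ra|.
\end{equation}
As in~\cite{CLP}, this turns weak estimates into strong ones. Next, for each solution $\theta$ and each $\varphi\in H$ there are constants $o_\varphi(\delta)$, tending to zero as $\delta\downarrow0$, such that for all $r$,
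\begin{equation}\label{modulus}
E\Big[\sup_{t\in[r,r+\delta]}|\la\theta_t-\theta_r,\varphi\ra|\,\Big|\,\F_r\Big]\leq o_\varphi(\delta)\quad\text{a.s.}
\end{equation}
For smooth $\varphi$ this follows from~\eqref{weak} and Doob's inequality. The general case follows by density, as $\|\theta_t\|$ is bounded.

\subsection{A general setting for both support theorems}

Let $\theta=(\theta^1,\dots,\theta^m)$ consist of solutions on an interval $[s,s']$ with the same drift. Operators on $H$ act componentwise on $H^m$. We introduce two further conditions.

\begin{enumerate}[label=(C.\arabic*),ref=C.\arabic*,leftmargin=3em,start=4]
\item\label{C4} $\|\theta^i_t\|\leq\|\theta^i_r\|$ a.s.\ for all $i$ and $s\leq r\leq t\leq s'$.
\item\label{C5} For each $\eps>0$ there are $\delta\in(0,\eps)$ and a compact self-adjoint operator $K$ with $0\leq K\leq I$ such that $E[\|\theta_{r+\delta}\|^2\,|\,\F_r]\leq\la\theta_r,K\theta_r\ra+\eps$ a.s.\ for all $r\in[s,s'-\delta]$.
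\end{enumerate}
By weak continuity, for fixed $r$ the null set in~\eqref{C4} can be chosen independently of $t$.

\begin{Theorem}\label{step}
Let~\eqref{C4} hold, let $R$ be doubly stochastic and let $f\in H^m$. Assume~\eqref{C5} or $\|Rf\|=\|f\|$. Suppose that $\eta\geq0$ and that $\|\theta_s-f\|\leq\eta$ on an event $A\in\F_s$ with $P(A)>0$. Then for each $\eps>0$ there is an event $A'\subset A$ in $\F_{s'}$ with $P(A')>0$ on which
\begin{align}
\|\theta_{s'}-Rf\|&\leq\eta+\eps,\label{step1}\\
\sup_{t\in[s,s']}\|\theta^i_t-f^i\|&\leq\eta+\eps+(2\la f^i-Rf^i,f^i\ra)^{1/2}\quad\text{for all $i$.}\label{step2}
\end{align}
\end{Theorem}

The proof has two stages. First, the solution is forced to follow a controlled flow, which turns $f$ into $Rf$ plus a rapidly oscillating remainder. Then the noise acts freely for a short time and, by~\eqref{C5}, removes the remainder. The bound~\eqref{step2} prevents large excursions in between.

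\section{Estimates for the mean energy spectrum}\label{S3}

\subsection{An equation in Fourier space}

Let $\theta$ be a solution on $[s,T]$, let $A\in\F_s$ and set $a_t(k):=E[\one_A|\hat\theta_t(k)|^2]$. For bounded functions $v$ on $\Z^d$ we define
\[
Qv(k):=\sum_{l\neq k}q(k,l)(v(l)-v(k)),\qquad q(k,l):=4\pi^2\,k\cdot C_{l-k}k.
\]
The rates $q$ are symmetric, because $C_{l-k}(l-k)=0$. We have
\[
\sum_nL_n^2e_{-k}=-4\pi^2(k\cdot C(0)k)e_{-k}\quad\text{and}\quad\sum_n\Big|\int\theta_t\,L_ne_{-k}\,dx\Big|^2=\sum_{l\neq k}q(k,l)|\hat\theta_t(l)|^2.
\]
Hence It\^o's formula yields the spectral equation, which is well known for $b=0$ (see~\cite{Ga}):
\begin{equation}\label{spec}
\frac{d}{dt}a_t(k)=Qa_t(k)+\zeta_t(k),\qquad\zeta_t(k):=2\operatorname{Re}E\Big[\one_A\overline{\hat\theta_t(k)}\int\theta_t\,b_t\cdot\nabla e_{-k}\,dx\Big].
\end{equation}
It also holds for complex-valued solutions.

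\begin{Lemma}\label{maxp}
\begin{enumerate}[(i)]
\item Let $v$ be bounded and $B\subset\Z^d$. If $(1-Q)v\geq0$ on $B$, $v\geq0$ outside $B$ and $\liminf_{|k|\to\infty}v(k)\geq0$, then $v\geq0$.
\item If $b=0$, then two solutions that agree at time $s$ coincide.
\end{enumerate}
\end{Lemma}

\begin{proof}
If $v$ took a negative value, it would attain a negative minimum in $B$, where $Qv\geq0$. This contradicts $(1-Q)v\geq0$. For (ii), let $a$ be the spectrum of the difference, with $A=\Omega$. Then $v:=-\int_s^Te^{-t}a_t\,dt$ is summable and $(1-Q)v=e^{-T}a_T\geq0$. By (i), $v\geq0$, and so $a=0$.
\end{proof}

\subsection{A dichotomy for arbitrary covariances}

We use the following special case of a theorem of Bogachev, Krylov and R\"ockner \cite[Theorem 2.1]{BKR}. Let $\mu$ be a finite nonnegative measure on an open subset of $\R^d$, and let $\Sigma$ be a continuous field of positive definite matrices on this set. If $|\int\Sigma:\nabla^2\varphi\,d\mu|\leq c\|\varphi\|_\infty$ for all test functions $\varphi$, then $\mu$ is absolutely continuous.

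\begin{Proposition}\label{dicho}
Let $S$ be as in Lemma~\ref{basic}(ii), defined for all $0\leq s\leq t<\infty$, and set $w(k):=\int_0^\infty e^{-t}E[\|S_{0,t}e_k\|^2]\,dt$. Then either $w\equiv1$, or $w(k)\to0$ as $|k|\to\infty$.
\end{Proposition}

\begin{proof}
Let $G(k,l):=\int_0^\infty e^{-t}E[|\widehat{S_{0,t}e_k}(l)|^2]\,dt$. Then $\sum_lG(k,l)=w(k)\leq1$, and~\eqref{spec} gives $(1-Q)G(k,\cdot)=\one_{\{k\}}$. Let $G_n$ be the inverse of the symmetric matrix obtained by restricting $1-Q$ to $B_n:=\{|l|\leq n\}$, extended by zero. For $k\in B_n$, Lemma~\ref{maxp}(i) shows that
\[
0\leq G_n(k,\cdot)\leq G(k,\cdot)\leq G_n(k,\cdot)+\sup_{|l|>n}G(k,l).
\]
Therefore $w_n:=\sum_lG_n(\cdot,l)$ converges pointwise to $w$. Since $(1-Q)w_n=1$ on $B_n$, we obtain $(1-Q)w=1$. By Lemma~\ref{maxp}(i), every bounded nonnegative solution $v$ of $(1-Q)v=1$ dominates each $w_n$, and hence $w$.

If $R$ is doubly stochastic with kernel $R(x,dy)$, then
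\[
\|Re_k\|^2=\iiint e_k(y-y')\,R(x,dy)\,R(x,dy')\,dx
\]
is a positive definite function of $k$. So is $w$, and $w(0)=1$. By Herglotz's theorem, $w(k)=\int e_k\,d\mu$ for a probability measure $\mu$ on $\T^d$. With $\Sigma(z):=C(0)-C(z)$ we have
\[
\sum_{l\neq k}q(k,l)(e_l(z)-e_k(z))=\Sigma(z):\nabla^2e_k(z).
\]
Thus $(1-Q)w=1$ says that $\int(\varphi-\Sigma:\nabla^2\varphi)\,d\mu=\varphi(0)$ for all smooth $\varphi$.

The matrix $\Sigma(z)=\sum_jC_j(1-\cos(2\pi j\cdot z))$ is positive definite for $z\neq0$. Indeed, if $\xi\cdot\Sigma(z)\xi=0$ with $\xi\neq0$, then~\eqref{C1} gives $e_j(z)=1$ for all $j\notin\R\xi$. These $j$ generate $\Z^d$, so $z=0$. The cited theorem now shows that $\mu$ is absolutely continuous away from the origin. By the Riemann--Lebesgue lemma, $w(k)\to\mu_0:=\mu(\{0\})$ as $|k|\to\infty$.

If $\mu_0=1$, then $w\equiv1$. Otherwise, $v:=(w-\mu_0)/(1-\mu_0)$ solves $(1-Q)v=1$ and tends to zero at infinity. It is nonnegative by Lemma~\ref{maxp}(i), so $w\leq v$. Letting $|k|\to\infty$ gives $\mu_0=0$.
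\end{proof}

\subsection{Kraichnan covariances in the presence of a drift}\label{S33}

In this subsection we assume~\eqref{C3} and test~\eqref{spec} with the weights
\[
V_N(k):=(1+|k|^2/N^2)^{\alpha-1},\qquad N\geq1.
\]
The resulting bound is a form of anomalous regularization. Related estimates are proven in~\cite{GGM,GLP,LT,Ro2}.

\begin{Lemma}\label{lattice}
There are $\underline c,\overline c,N_0>0$ such that for all $N\geq N_0$ and $k\in\Z^d$,
\[
\underline c\,\frac{|k|^2}{N^2+|k|^2}\leq-N^{2\alpha-2}QV_N(k)\leq\overline c\,\frac{|k|^2}{N^2+|k|^2}.
\]
\end{Lemma}

\begin{proof}
We may assume $k\neq0$. Set $M:=(N^2+|k|^2)^{1/2}$, $\eta:=N/M$, $\kappa:=k/M$ and $\omega:=k/|k|$, so that $\eta^2+|\kappa|^2=1$. With $F(y):=(\eta^2+|y|^2)^{\alpha-1}$ and
\[
\Theta(y):=|y|^{-d-2\alpha}|\Pi_y\omega|^2\Big(\frac{F(\kappa+y)+F(\kappa-y)}2-F(\kappa)\Big),
\]
we find that
\[
N^{2\alpha-2}QV_N(k)=4\pi^2|\kappa|^2J,\qquad J:=M^{-d}\sum_{j\neq0}c_j\Theta(j/M).
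\]

We claim that $|\Theta(y)|\leq c|y|^{-d-2\alpha}\min\{1,|y|^2\}$, with $c$ independent of $(\eta,\kappa,\omega)$. For $|y|\leq1/2$ this follows from Taylor's formula, because $\eta^2+|x|^2\geq1/4$ whenever $|x-\kappa|\leq1/2$. For $|y|>1/2$ we note that $F(\kappa)=1$, and that $F\leq4$ if $\eta\geq1/2$. If $\eta<1/2$, then $|\kappa|\geq1/2$ and
\[
|\Pi_y\omega|=|\Pi_y(\kappa\pm y)|/|\kappa|\leq\min\{1,2|\kappa\pm y|\}.
\]
Hence $|\Pi_y\omega|^2F(\kappa\pm y)\leq4$ in all cases. This proves the claim, which gives the upper bound.

Suppose that the lower bound fails for all $\underline c$ and $N_0$. Then there is a sequence of pairs $(N,k)$ with $N\to\infty$ along which $\liminf J\geq0$ and $(\eta,\kappa,\omega)$ converges. By dominated convergence, the Riemann sums $J$ tend to a positive multiple of $\int_{\R^d}\Theta\,dy$, formed with the limiting parameters. Since $\kappa=|\kappa|\omega$, polar coordinates show that this integral is a positive multiple of
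\[
\int_0^\infty r^{-1-2\alpha}\int_0^\pi\big((1+r^2+2r|\kappa|\cos\vartheta)^{\alpha-1}-1\big)\sin^d\vartheta\,d\vartheta\,dr.
\]
The weight $\sin^d\vartheta$ is that of the unit sphere in $\R^{d+2}$. So, up to a positive factor, the inner integral is the mean of $x\mapsto(\eta^2+|x|^2)^{\alpha-1}$ over a sphere of radius $r$ in $\R^{d+2}$, minus the value at its centre, which has norm $|\kappa|$. This function is superharmonic on $\R^{d+2}$, as $0<2-2\alpha\leq d$, and it vanishes at infinity. Hence the inner integral is nonpositive for all $r$ and negative for large $r$, a contradiction.
\end{proof}

\begin{Proposition}\label{energy}
Let $\theta$ be a solution on $[s,T]$ with $|\theta|\leq\ell$, and let $A\in\F_s$. Set $X_N(t):=\sum_kV_N(k)a_t(k)$ and $Y(t):=\sum_ka_t(k)$. Then for $N\geq N_0$ and $t\in[s,T]$,
\begin{equation}\label{energyineq}
X_N(t)+\underline cN^{2-2\alpha}\int_s^t(Y-X_N)(r)\,dr\leq X_N(s)+\int_s^t\gamma_N(r)\,dr.
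\end{equation}
Here $\gamma_N\to0$ pointwise and $0\leq\gamma_N\leq c_bP(A)$, where $c_b:=d\ell^2\sup\|\nabla b\|_{L^1}$.
\end{Proposition}

\begin{proof}
For $N'>N$ let $V:=V_N-(N/N')^{2-2\alpha}V_{N'}$. Then $|k|^2V(k)$ is bounded. Since $q(k,l)\leq4\pi^2|k|^2\tr C_{l-k}$ and $b\theta\in L^2$, we may multiply~\eqref{spec} by $V(k)$ and sum, with all series converging absolutely. By the symmetry of $q$,
\begin{equation}\label{summed}
\sum_kV(k)(a_t(k)-a_s(k))=\int_s^t\sum_k\big(QV(k)\,a_r(k)+V(k)\zeta_r(k)\big)\,dr.
\end{equation}
Lemma~\ref{lattice} and the inequality $1-V_N(k)\leq|k|^2/(N^2+|k|^2)$ yield
\begin{equation}\label{QV}
N^{2\alpha-2}QV(k)\leq-\underline c\,(1-V_N(k))+\overline c\,|k|^2/(N'^2+|k|^2).
\end{equation}

For the drift term we write $V(k)=\int_0^\infty e^{-\tau|k|^2/N^2}(1-e^{\tau-\tau N'^2/N^2})\,\nu(d\tau)$, with the probability measure $\nu(d\tau):=\Gamma(1-\alpha)^{-1}\tau^{-\alpha}e^{-\tau}d\tau$. Let $\rho_\tau$ be the Gaussian density on $\R^d$ with Fourier transform $e^{-\tau|k|^2}$. Then $\sum_ke^{-\tau|k|^2}\zeta_r(k)=E[\one_AI_\tau]$, where
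\[
I_\tau:=2\la\theta_r,b_r\cdot\nabla\rho_\tau*\theta_r\ra=\int_{\T^d}\int_{\R^d}\theta_r(x)\theta_r(x-y)\big(b_r(x)-b_r(x-y)\big)\cdot\nabla\rho_\tau(y)\,dy\,dx.
\]
This is the commutator of DiPerna and Lions~\cite{DL}. As $\int|y||\nabla\rho_\tau|\,dy=d$, we have $|I_\tau|\leq c_b$. Rescaling $y$ shows that $I_\tau\to-\int\theta_r^2\operatorname{div}b_r\,dx=0$ as $\tau\downarrow0$. Therefore
\[
\Big|\sum_kV(k)\zeta_r(k)\Big|\leq\gamma_N(r):=\int_0^\infty E[\one_A|I_{\tau/N^2}|]\,\nu(d\tau),
\]
and $\gamma_N$ has the asserted properties. We insert this bound and~\eqref{QV} into~\eqref{summed}, and let $N'\to\infty$ using dominated convergence.
\end{proof}

\begin{Corollary}\label{cor}
Two bounded solutions with the same drift that agree at time $s$ coincide. A bounded solution that satisfies~\eqref{C4} also satisfies~\eqref{C5}, with $\delta$ and $K$ depending only on $\eps$, the noise and the bounds on $\theta$ and $b$.
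\end{Corollary}

\begin{proof}
For the difference of the two solutions, \eqref{energyineq} gives $X_N(t)\leq\int_s^t\gamma_N\,dr$. Letting $N\to\infty$ shows that $Y(t)=0$.

For the second claim we apply~\eqref{energyineq} on $[r,r+\delta]$ with $A\in\F_r$. Put $\Lambda:=\underline cN^{2-2\alpha}$ and $X:=X_N(r)+c_b\delta P(A)$. On this interval $X_N\leq X$, and $\Lambda\int(Y-X_N)\leq X$. Since $Y$ is nonincreasing, $\delta Y(r+\delta)\leq(\delta+1/\Lambda)X$. Thus,
\[
Y(r+\delta)\leq X_N(r)+\Big(c_b\delta+\frac{\ell^2+c_b\delta}{\Lambda\delta}\Big)P(A).
\]
We choose $\delta$ small and then $N$ large, and let $K$ be the Fourier multiplier $V_N$. As $A$ is arbitrary, \eqref{C5} follows.
\end{proof}

\section{Steering along controlled flows}\label{S4}

\subsection{Cancellation of the low modes by a change of measure}

Proving a support inclusion by an adapted Girsanov transformation goes back to Mackevi\v cius~\cite{Ma} and to Millet and Sanz-Sol\'e~\cite{MS}. Here only finitely many modes can be transformed. We confine them by a strong linear feedback and remove the resulting fast terms with a perturbed test function, in the manner of~\cite{PSV}.

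\begin{Proposition}\label{steer}
Let $\theta=(\theta^1,\dots,\theta^m)$ satisfy~\eqref{C4} on $[s,s']$. Let $u$ be a control, $f\in H^m$ and $A\in\F_s$ with $P(A)>0$. Then for each $\eps>0$,
\[
P\Big(A\cap\Big\{\sup_{t\in[s,s']}\|\theta_t-\Phi^u_{s,t}f\|\leq\|\theta_s-f\|+\eps\Big\}\Big)>0.
\]
\end{Proposition}

\begin{proof}
By density we may assume that $f$ is smooth, so that $\psi_t:=\Phi^u_{s,t}f$ is smooth. For $N\in\mathbb N$ we decompose
\[
b_t-u_t=\sum_{n\leq N}v^n_t\sigma_n+v^{>N}_t
\]
orthogonally in $L^2$. The coefficients $v^n$ are bounded. By~\eqref{C2}, the number
\[
\tau_N:=\sup\|v^{>N}\|+\sum_{n>N}\|\sigma_n\|_\infty^2+\Big(\sum_{n>N}\|\sigma_n\|_\infty^2\Big)^{1/2},
\]
where the supremum is over all times and outcomes, tends to zero as $N\to\infty$.

Let $Z^n_t:=W^n_t-W^n_s+\int_s^tv^n_r\,dr$ for $n\leq N$. By Girsanov's theorem, $Z=(Z^1,\dots,Z^N)$ is a Brownian motion on $[s,s']$ under an equivalent measure. For $\lambda\geq1$ we change this measure once more, using the exponential martingale
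\[
\exp\Big(-\lambda\int_s^tZ\cdot dZ-\frac{\lambda^2}2\int_s^t|Z|^2dr\Big)=\exp\Big(\frac\lambda2\big(N(t-s)-|Z_t|^2\big)-\frac{\lambda^2}2\int_s^t|Z|^2dr\Big),
\]
which is bounded. The resulting measure $P_\lambda$ is equivalent to $P$ and agrees with it on $\F_s$. Under $P_\lambda$ we have $dZ=-\lambda Z\,dt+dB$, where $B^1,\dots,B^N,W^{N+1},\dots$ are independent Brownian motions. In particular,
\begin{equation}\label{OU}
\sup_tE_\lambda[|Z_t|^p]=O(\lambda^{-p/2})\quad\text{for $p\geq1$,}\qquad E_\lambda\big[\sup_t|Z_t|^4\big]=O(\lambda^{-1}).
\end{equation}
The second bound follows from It\^o's formula for $|Z|^4$ and the Burkholder--Davis--Gundy inequality.

For $z\in\R^N$ we set $L_z:=\sum_{n\leq N}z^nL_n$ and $D_n:=\partial_{z^n}+L_n$, and we define
\[
\Psi(t,z):=\psi_t-L_z\psi_t+\tfrac12L_z^2\psi_t.
\]
By~\eqref{weak} and It\^o's formula, with $\Psi$ and its derivatives evaluated at $(t,Z_t)$,
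\begin{equation}\label{ito}
\begin{split}
d\la\theta_t,\Psi\ra&=\Big\la\theta_t,(\partial_t+u\cdot\nabla)\Psi+\frac12\sum_{n\leq N}D_n^2\Psi\Big\ra dt+\sum_{n\leq N}\la\theta_t,D_n\Psi\ra\,dZ^n_t\\
&\quad+\Big\la\theta_t,v^{>N}_t\cdot\nabla\Psi+\frac12\sum_{n>N}L_n^2\Psi\Big\ra dt+\sum_{n>N}\la\theta_t,L_n\Psi\ra\,dW^n_t.
\end{split}
\end{equation}
A direct computation gives $D_n\Psi=\frac12(L_zL_n-L_nL_z)\psi+\frac12L_nL_z^2\psi$. Consequently,
\[
\sum_{n\leq N}z^nD_n\Psi=\tfrac12L_z^3\psi,
\]
and each of $D_n\Psi$, $D_n^2\Psi$, $(\partial_t+u\cdot\nabla)\Psi$ and $\Psi-\psi$ is a polynomial in $z$ of degree at most two that vanishes at $z=0$.

We insert $dZ=-\lambda Z\,dt+dB$ into the first line of~\eqref{ito}. For fixed $N$, its drift is then $O(|Z|+|Z|^2+\lambda|Z|^3)$, and the integrands of its martingale part are $O(|Z|+|Z|^2)$. By~\eqref{OU}, its integral tends to zero as $\lambda\to\infty$, in the sense of the expected supremum under $P_\lambda$. For the same reason, $\Psi$ may be replaced by $\psi$ on the left-hand side and in the second line. Since $L_n^2=\sigma_n\otimes\sigma_n:\nabla^2$, we conclude that
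\[
\limsup_{\lambda\to\infty}E_\lambda\Big[\sup_{t\in[s,s']}|\la\theta_t,\psi_t\ra-\la\theta_s,f\ra|\Big]\leq c\,\tau_N,
\]
with $c$ independent of $N$.

We now choose $N$ and then $\lambda$ so that this expectation is less than $\eps^2P(A)/2$. As $P_\lambda(A)=P(A)$, Markov's inequality shows that the supremum is at most $\eps^2/2$ on a subset of $A$ of positive measure. On this subset the asserted bound follows from~\eqref{C4} and~\eqref{ws}.
\end{proof}

\subsection{Controls that approximate a doubly stochastic operator}

It is classical that doubly stochastic operators are weak limits of measure-preserving maps~\cite{Br}, and that permutations of cubes can be approximated by smooth incompressible flows~\cite{BG,DoDr}. We need in addition a bound at all intermediate times.

\begin{Lemma}\label{controls}
Let $R$ be doubly stochastic and $s<s'$. There are controls $u_n$, supported in $(s,s')$ in time, such that for each $f\in H$ the sequence $\Phi^{u_n}_{s,s'}f$ converges weakly to $Rf$ and
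\[
\limsup_{n\to\infty}\sup_{t\in[s,s']}\|\Phi^{u_n}_{s,t}f-f\|^2\leq2\la f-Rf,f\ra.
\]
\end{Lemma}

\begin{proof}
Let $\mathscr G_n$ be the partition of $[0,1)^d$ into cubes of side $2^{-n}$, and fix $n$ and $\eps>0$. By density it suffices to find a control $u$ such that
\begin{equation}\label{goal}
|\la\Phi^u_{s,s'}f-Rf,g\ra|\leq\eps\quad\text{and}\quad\sup_t\|\Phi^u_{s,t}f-f\|^2\leq2\la f-Rf,f\ra+\eps
\end{equation}
for all $\mathscr G_n$-measurable $f$ and $g$ that are bounded by one. Let $n'>n$. We call the elements of $\mathscr G_{n'}$ \emph{cells} and denote their volume by $v:=2^{-n'd}$.

\emph{A permutation of the cells.} The numbers $r_{BB'}:=\la R\one_B,\one_{B'}\ra$, where $B,B'\in\mathscr G_n$, are nonnegative and have row and column sums $2^{-nd}$. So there is a permutation of the cells that moves at least $\lfloor r_{BB'}/v\rfloor$ cells from $B$ to $B'$, for all $B$ and $B'$. The induced unitary operator $\tilde R$ satisfies
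\begin{equation}\label{perm}
|\la\tilde Rf-Rf,g\ra|\leq2\cdot4^{nd}v.
\end{equation}

\emph{Its factorization.} We carry out the cycles of the permutation one after another. For a cycle $B_1\to\dots\to B_p\to B_1$ of cells, we exchange the contents of $B_1$ and $B_2$, then those of $B_1$ and $B_3$, and so on. After each exchange, every cell other than $B_1$ holds either its initial or its final content. Each exchange is in turn a product of swaps of neighbouring cells, going back and forth along a chain of at most $d2^{n'}$ cells that starts at $B_1$. Outside the current chain, every intermediate function $f_*$ therefore agrees at each point with $f$ or with $\tilde Rf$. It follows that
\begin{equation}\label{inter}
\|f_*-f\|^2\leq\|\tilde Rf-f\|^2+4d2^{n'}v=2\la f-\tilde Rf,f\ra+4d\,2^{-n'(d-1)}.
\end{equation}
This remains true if $f_*$ is rearranged arbitrarily within the chain. Since $d\geq2$, we can fix $n'$ so that~\eqref{perm} and~\eqref{inter} give the bounds in~\eqref{goal} for these functions, with $\eps/2$ in place of $\eps$.

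\emph{Smooth swaps.} After an affine change of variables, two neighbouring cells are the halves $\{x_1<0\}$ and $\{x_1>0\}$ of the box $(-1,1)^d$. For $p\in\mathbb N$ the Hamiltonian $h:=(x_1^{2p}+x_2^{2p})^{1/p}$ is even and homogeneous of degree two. Its nontrivial orbits thus have a common period $2t_0$, and its flow at time $t_0$ is $(x_1,x_2)\mapsto(-x_1,-x_2)$.

Let $\chi_1$ be smooth, constant near $0$, zero near $[1,\infty)$ and of slope $t_0$ on most of $(0,1)$. Let $\chi_2(x_3,\dots,x_d)$ be a cutoff that equals one on most of $(-1,1)^{d-2}$, with $\chi_2:=1$ if $d=2$. The field $(\partial_2,-\partial_1,0,\dots,0)(\chi_1(h)\chi_2)$ is smooth, divergence-free, of mean zero and supported in the box. For large $p$ and suitable $\chi_1$ and $\chi_2$, its time-one map exchanges the two cells outside a set of arbitrarily small measure.

We run these flows successively in $(s,s')$, with smooth time changes. There are finitely many swaps and all operators are unitary, so the errors in $H$ add up and their sum can be made arbitrarily small. This proves~\eqref{goal}.
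\end{proof}

\section{Proofs of the approximation result and the support representations}\label{S5}

\subsection{Proof of Lemma~\ref{basic}}

\begin{proof}[Proof of Lemma~\ref{basic}]
We first construct a solution on $[s,T]$ for any drift and any $\F_s$-measurable initial value $\xi$ with bounded norm. Let $b^n$ be spatial mollifications of $b$. The equation $dX=b^n(X)\,dt+\sum_{l\leq n}\sigma_l(X)\circ dW^l$, started at time $s$, generates a flow $X^n$ of volume-preserving diffeomorphisms~\cite{Ku}. The process $\theta^n_t:=\xi\circ(X^n_t)^{-1}$ satisfies $\theta^n_t\preceq\xi$, and it solves~\eqref{weak} with $b^n$ and truncated sums.

A subsequence converges weakly in $L^2(\Omega\times[s,T],H)$. The equation is linear, so the limit has a weakly continuous version $\theta$ that solves~\eqref{weak}. By Mazur's lemma, $\theta_t\preceq\xi$ almost everywhere on $\Omega\times[s,T]$. By weak continuity this holds a.s.\ for all $t$. In particular, $\theta$ is bounded if $\xi$ is.

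(i) We apply this construction with $\xi=\theta_s$. By Lemma~\ref{maxp}(ii) or Corollary~\ref{cor}, it reproduces the given admissible solution on $[s,T]$.

(ii) For $b=0$ and deterministic $\xi=f$, the solution is a functional of the increments of $(W^n)$ after time $s$. By uniqueness it is linear in $f$. Working on a countable dense set, we obtain random operators with $S_{s,t}f\preceq f$ for all $f$, which are thus doubly stochastic. Approximation by simple random variables shows that $S_{s,\cdot}\xi$ is the solution with random initial value $\xi$. Uniqueness then gives the flow property.

For smooth $f$ and $g$, the Burkholder--Davis--Gundy inequality bounds the $L^p(P)$-norm of $\la S_{s,t}f-S_{s,t'}f,g\ra$ by $c|t-t'|^{1/2}$. For $s\leq s'\leq t$ we have
\begin{equation}\label{ins}
\|S_{s,t}f-S_{s',t}f\|^2\leq\|S_{s,s'}f-f\|^2\leq2\la f-S_{s,s'}f,f\ra\quad\text{a.s.}
\end{equation}
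So Kolmogorov's criterion provides a version that is weakly continuous in $(s,t)$.

(iii) The law of $S_{s,t}$ depends only on $t-s$. It is invariant under conjugation by translations, since a translation merely rotates the pairs of Brownian motions attached to the sine and cosine fields. Hence $K_t:=E[S_{0,t}^*S_{0,t}]$ is the Fourier multiplier with symbol $E[\|S_{0,t}e_k\|^2]$, which is nonincreasing in $t$.

We apply Proposition~\ref{dicho}. If $w\equiv1$, then $K_t=I$ for all $t$, and the contractions $S_{s,t}$ are a.s.\ isometries. Otherwise, the symbol is at most $w(k)/(1-e^{-t})$ and tends to zero, so $K_t$ is compact for $t>0$. Under~\eqref{C3}, the first case is excluded by Corollary~\ref{cor}, applied with $\eps=1/4$ to the initial values $\cos(2\pi k\cdot x)$ for large $k$.
\end{proof}

Admissible solutions therefore satisfy~\eqref{C4}. If the noise is dissipative, they also satisfy~\eqref{C5}. For $b=0$ we take $K=K_\delta$ and use that $S_{r,r+\delta}$ is independent of $\F_r$. This choice works for any vector of solutions. In the other case we use Corollary~\ref{cor}.

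\subsection{Proofs of Theorems~\ref{step}, \ref{flowthm} and~\ref{scalarthm}}

\begin{proof}[Proof of Theorem~\ref{step}]
Set $g:=Rf$ and $\varrho_i:=(2\la f^i-Rf^i,f^i\ra)^{1/2}$. If $\|g\|=\|f\|$, then the weak convergence in Lemma~\ref{controls} is strong, and the claim follows from Proposition~\ref{steer}.

Now assume~\eqref{C5} and let $\eps'\in(0,1)$. We choose $\delta<s'-s$ and $K$ such that the bound in~\eqref{C5} holds with $\eps'$. By taking $\delta$ small, we also ensure that the right-hand side of~\eqref{modulus} is at most $\eps'$ for every component $\theta^i$ and for $\varphi\in\{f^i,g^i\}$. Let $r:=s'-\delta$. As $K$ is compact, Lemma~\ref{controls} yields a control $u$ on $[s,r]$ such that $\psi:=\Phi^u_{s,r}f$ satisfies
\[
\|K^{1/2}(\psi-g)\|+|\la\psi-g,g\ra|\leq\eps'\quad\text{and}\quad\sup_{t\in[s,r]}\|\Phi^u_{s,t}f^i-f^i\|\leq\varrho_i+\eps'\quad\text{for all $i$.}
\]
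By Proposition~\ref{steer}, there is an event $A_1\subset A$ in $\F_r$ of positive probability on which $\|\theta_t-\Phi^u_{s,t}f\|\leq\eta+\eps'$ for all $t\in[s,r]$. In particular,
\begin{equation}\label{first}
\sup_{t\in[s,r]}\|\theta^i_t-f^i\|\leq\eta+\varrho_i+2\eps'\quad\text{on $A_1$.}
\end{equation}

Let $\xi:=\theta_r-\psi$. Then $\|K^{1/2}\theta_r\|\leq\|g+\xi\|+\eps'$ and $\la\theta_r,g\ra\geq\la g+\xi,g\ra-\eps'$. Writing $c$ for constants that depend only on $m$, $\eta$ and $\|f\|$, we obtain on $A_1$ that
\begin{align*}
E[\|\theta_{s'}-g\|^2\,|\,\F_r]&\leq\|K^{1/2}\theta_r\|^2-2\la\theta_r,g\ra+\|g\|^2+c\eps'\\
&\leq\|g+\xi\|^2-2\la g+\xi,g\ra+\|g\|^2+c\eps'=\|\xi\|^2+c\eps'.
\end{align*}
Here $\|\xi\|\leq\eta+\eps'$. Consider the event that~\eqref{step1} fails or that $|\la\theta^i_t-\theta^i_r,f^i\ra|>\sqrt{\eps'}$ for some $i$ and some $t\in[r,s']$. By Markov's inequality, its conditional probability given $\F_r$ is at most
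\[
\frac{\eta^2+c\eps'}{(\eta+\eps)^2}+m\sqrt{\eps'}\quad\text{on $A_1$.}
\]
This is less than one for small $\eps'$. So the complement $A'$ of that event in $A_1$ has positive probability. On $A'$ we have~\eqref{step1}, and~\eqref{ws} gives
\[
\|\theta^i_t-f^i\|^2\leq\|\theta^i_r-f^i\|^2+2\sqrt{\eps'}\quad\text{for $t\in[r,s']$.}
\]
Together with~\eqref{first}, this proves~\eqref{step2} once $\eps'$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{flowthm}]
Let $U\in\supp(S)$. Then $U_{s,s}=I$, and each $U_{s,t}$ is a strong limit of doubly stochastic operators, which are isometries in the conservative case. Both properties pass to the limit. Given $s\leq r\leq t$ and $f\in H$, we apply~\eqref{tube} to the two functions $f$ and $U_{s,r}f$. The flow property of $S$ yields $\|U_{s,t}f-U_{r,t}U_{s,r}f\|\leq3\eps$ for each $\eps>0$. So $U$ is an evolution system of the asserted kind.

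Conversely, let $U$ be such a system, let $\eps\in(0,1)$ and let $f_1,\dots,f_p$ have norm at most one. The set $\mathscr K$ of all $U_{s,t}f_i$ is compact. Hence there is a partition $0=t_0<\dots<t_n=T$ such that
\begin{equation}\label{mesh}
\|U_{s,t}g-g\|\leq\eps^2\quad\text{for all $g\in\mathscr K$ and $t_k\leq s\leq t\leq t_{k+1}$.}
\end{equation}
We apply Theorem~\ref{step} successively for $k=0,\dots,n-1$. In step $k$ the interval is $[t_k,t_{k+1}]$, and
\[
\theta=(S_{t_j,\cdot}f_i)_{j\leq k,\,i\leq p},\qquad f=(U_{t_j,t_k}f_i)_{j\leq k,\,i\leq p},\qquad R=U_{t_k,t_{k+1}},\qquad\eta=k\eps/n.
\]
The tolerance is $\eps/n$, and $A$ is the event produced by the previous step, with $A=\Omega$ for $k=0$. The new components, those with $j=k$, start without error. So~\eqref{step1} supplies the hypothesis of the next step. By~\eqref{step2} and~\eqref{mesh}, we end with an event of positive probability on which
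\begin{equation}\label{oneparam}
\|S_{t_j,t}f_i-U_{t_j,t_k}f_i\|\leq3\eps\quad\text{for all $i$, all $j\leq k$ and all $t\in[t_k,t_{k+1}]$.}
\end{equation}

Let $s\leq t$ be rational with $s\in[t_j,t_{j+1}]$ and $t\in[t_k,t_{k+1}]$, where $j\leq k$. By the flow property and~\eqref{oneparam}, a.s.\ on this event,
\[
\|S_{s,t}f_i-S_{t_j,t}f_i\|\leq\|f_i-S_{t_j,s}f_i\|\leq3\eps.
\]
In the same way, \eqref{mesh} gives $\|U_{s,t}f_i-U_{t_j,t_k}f_i\|\leq2\eps^2$. Combining these bounds with~\eqref{oneparam}, we get $\|S_{s,t}f_i-U_{s,t}f_i\|\leq8\eps$. By weak continuity this extends to all $s\leq t$, so $U\in\supp(S)$.

Finally, limits of controlled flows are evolution systems of doubly stochastic isometries. If $U$ is such a system, then the convergence in Lemma~\ref{controls} is strong for $R=U_{t_k,t_{k+1}}$. Concatenating suitable controls from that lemma gives~\eqref{oneparam} with $\Phi^u$ in place of $S$. The preceding estimates then show that $U$ lies in the closure of the controlled flows.
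\end{proof}

\begin{proof}[Proof of Theorem~\ref{scalarthm}]
The stated conditions are necessary by Lemma~\ref{basic}, since the convex order and the equality of norms are closed relations.

Conversely, let $0=t_0<t_1<\dots<t_n\leq T$ and $g_n\preceq\dots\preceq g_1\preceq g_0:=f$, with equal norms in the conservative case. By~\eqref{Ryff} there are doubly stochastic operators $R_k$ with $R_kg_k=g_{k+1}$. We apply Theorem~\ref{step} successively on the intervals $[t_k,t_{k+1}]$, with $\eta=k\eps/n$ and tolerance $\eps/n$. With positive probability, we then have for all $k<n$ that
\[
\|\theta_{t_{k+1}}-g_{k+1}\|\leq\eps\quad\text{and}\quad\sup_{t\in[t_k,t_{k+1}]}\|\theta_t-g_k\|\leq\eps+(2\|f\|\,\|g_{k+1}-g_k\|)^{1/2}.
\]
The first bound proves the claim on the finite-dimensional laws. For a continuous path $\phi$ with the stated properties, we take $g_k:=\phi_{t_k}$ along a sufficiently fine partition of $[0,T]$. The second bound and the uniform continuity of $\phi$ then give $\sup_t\|\theta_t-\phi_t\|\leq3\eps$.
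\end{proof}

\begin{Remark}\label{disc}
Let $b=0$. By~\eqref{ins} and stationarity in time, $E[\|S_{s,t}f\|^2]$ is continuous in $(s,t)$. Together with weak continuity, this shows that $(s,t)\mapsto S_{s,t}f$ is strongly continuous in probability. Suppose that an arbitrary family $U$ satisfies~\eqref{tube}, with the event understood to contain a measurable set of positive probability. Every sequence $(s_n,t_n)\to(s,t)$ has a subsequence along which $S_{s_n,t_n}f\to S_{s,t}f$ a.s., and along it $\limsup_n\|U_{s_n,t_n}f-U_{s,t}f\|\leq2\eps$ for each $\eps>0$. Hence $U$ is strongly continuous. The same argument applies to the paths $\phi$.
\end{Remark}

\end{document}
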